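\documentclass{article}

\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newcommand{\Li}{\mathcal{L}}
\newcommand{\LL}{\lvert \Li \rvert}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cp}[1]{\C P^{#1}}
\newcommand{\cpb}{\overline{\C P}{}^2}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\bG}{\overline{G}}

\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Spin}{Spin}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Theorem}{Theorem}
\newtheorem{Question}{Question}

\begin{document}

\title{The vanishing cycles of surfaces in threefolds}
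\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study the monodromy of a sufficiently ample linear system of surfaces in a simply connected projective threefold, with values in the smooth mapping class group of a member $X$. This monodromy can contain exotic diffeomorphisms. We show that one connected sum with $\cp{2}$ removes all of them. On $X\cs\cp{2}$, the monodromy group is isomorphic to the arithmetic group given by its action on homology, and homologous vanishing spheres are isotopic. This applies to surfaces of every degree $d\geq 5$ in $\cp{3}$, and to the fifth and higher powers of any ample line bundle on a smooth toric threefold.
\end{abstract}

\footnote{{\bf MSC Classification:} 14D05, 32S30, 57K40, 57R52}

\section{Introduction}

When a smooth algebraic surface $X$ acquires a node, an embedded $2$-sphere of self-intersection $-2$ shrinks to the singular point. The monodromy of the degeneration is the Dehn twist along this vanishing sphere.

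Let $X$ move in a linear system $\LL$ on a threefold, with discriminant $\D$. We would like to classify the vanishing spheres up to isotopy, and to determine the image of $\pi_1(\LL\setminus\D)$ in the mapping class group $\MCG(X)$. Questions of this kind were raised in all dimensions by Donaldson \cite{Do}. For curves in toric surfaces, Cr\'etois and Lang \cite{CL} determined when the monodromy is surjective, and they proposed surfaces in toric threefolds as a next case. The monodromy of curves is now well understood, by work of Salter \cite{Sal}, Calderon and Salter \cite{CS}, and Banerjee and Salter \cite{BS}. For three-dimensional hypersurfaces in $\cp{4}$, it was computed by Randal-Williams \cite{RW}. Both lines of work start from a good description of the mapping class group of the fibre. No such description exists in real dimension four.

What is known for surfaces is the action on homology. By Ebeling \cite{Eb1,Eb2} and Beauville \cite{Beau}, it is given by an explicit arithmetic group. A homologically trivial monodromy is topologically isotopic to the identity, and becomes smoothly so after connected sum with an unspecified number of copies of $S^2\times S^2$ (\cite{Qu}, \cite{GGHKP}). It need not be smoothly isotopic to the identity on $X$, as shown by Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM2} and by You and Zhang \cite{YZ}. For general exotic diffeomorphisms, one copy of $S^2\times S^2$ is not always enough \cite{Lin}.

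There is an older and smaller stabilization for algebraic surfaces. Mandelbaum and Moishezon \cite{MM} proved that if $X$ is a smooth surface in $\cp{3}$, then $X\cs\cp{2}$ is a connected sum of copies of $\cp{2}$ and $\cpb$. We show that the same operation removes everything exotic from the monodromy.

\begin{Theorem}
Let $Y$ be a smooth simply connected projective threefold and let $\Li=A^{\otimes 5}\otimes N$, with $A$ very ample and $N$ globally generated. Let $X\in\LL$ be smooth. The monodromy of a loop in $\LL\setminus\D$ is smoothly isotopic to the identity on $X\cs\cp{2}$ if and only if it acts trivially on $H_2(X,\Z)$.
\end{Theorem}

The monodromy group in $\MCG(X\cs\cp{2})$ is therefore isomorphic to the arithmetic group of Ebeling and Beauville. The vanishing cycles are classified in the same way.

\begin{Theorem}
Under the same assumptions, two oriented vanishing spheres are smoothly isotopic in $X\cs\cp{2}$ if and only if they are homologous.
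\end{Theorem}

\setcounter{Theorem}{0}

Every sufficiently ample line bundle has the required form, and so does $\OO(d)$ on $\cp{3}$ for all $d\geq5$. The first theorem is false without the summand $\cp{2}$, see \S\ref{sec:sharp}. We do not determine the monodromy group in $\MCG(X)$ itself, but Theorem \ref{thm:3} gives generators for its homologically trivial part.

The first theorem provides a section of $\MCG(X\cs\cp{2})\to\mathrm{Aut}(H_2)$ over an arithmetic group. For K3 surfaces, Baraglia and Konno \cite{BK} obtained such a section without stabilizing, from the moduli space of Einstein metrics. With $S^2\times S^2$ in place of $\cp{2}$, the second theorem is a special case of a theorem of Auckly, Kim, Melvin, Ruberman and Schwartz \cite{AKMRS}, which rests on Gabai's light bulb theorem \cite{Ga}. Their theorem is one of our main tools.

The proof starts from the following observation. A conic in $\cp{2}$, tubed to two disjoint vanishing spheres, is a sphere of square $4-2-2=0$. It allows us to split off a summand $S^2\times S^2$ and to classify the vanishing spheres of surfaces which already have two nodes. We then smooth these nodes one at a time. The classification survives each step because a certain complex of lattice vectors is simply connected. The same complex shows that at most one relation between Dehn twists remains undecided. It is carried by the singularity $x^3+y^3+z^4$, and we verify it by the method of Mandelbaum and Moishezon.

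In section \ref{sec:set}, we fix the setting and give the precise statements. Section \ref{sec:lat} contains the lattice theory and section \ref{sec:top} the four-dimensional topology. In section \ref{sec:nod}, we study linear systems of nodal surfaces. The theorems are proved in section \ref{sec:proof}, which ends with a discussion of the monodromy on $X$ itself.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Setting and statements}\label{sec:set}

\subsection{Setting}\label{sec:setting}

Homology has integer coefficients, isotopies are smooth, and $\MCG(Z)=\pi_0\mathrm{Diff}^+(Z)$. An embedded sphere $S$ of square $-2$ in a $4$-manifold has a Dehn twist $\tau_S$, whose mapping class depends only on the unoriented isotopy class of $S$. It reverses the orientation of $S$, and
\[
\tau_S^2=1,\qquad f\tau_Sf^{-1}=\tau_{f(S)}
\]
for every mapping class $f$, see \cite{Sei}.

We write $(a,b)=-a\cdot b$ for the opposite of the intersection form, and $q(a)=(a,a)/2$. A \emph{lattice} is a free abelian group of finite rank with an even symmetric form, possibly degenerate.

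\begin{Definition}
A root of a lattice $M$ is a vector $a\in M$ with $q(a)=1$ and $(a,M)=\Z$. We denote by $W(M)$ the group generated by the reflections $s_a(x)=x-(x,a)a$ in the roots of $M$.
\end{Definition}

For the moment, let $\Li$ be any very ample line bundle on a smooth projective threefold $Y$, such that the discriminant $\D\subset\LL$ is a hypersurface. Fix a smooth member $X$ and let
\[
\mu:\pi_1(\LL\setminus\D)\to\MCG(X)
\]
be the monodromy. The vanishing lattice $\Lambda=\ker(H_2(X)\to H_2(Y))$ is nondegenerate modulo torsion, by the hard Lefschetz theorem. In all our applications $Y$ is simply connected. Then so is $X$, and there is no torsion. A \emph{vanishing sphere} is the isotopy class of an oriented sphere in $X$ that is contracted along a path to a member with one node. The following is classical, see \cite{Lam}.

\begin{Proposition}\label{prop:lef}
The group $\im(\mu)$ is generated by the twists along the vanishing spheres of any Lefschetz pencil. It acts transitively on the vanishing spheres, and their classes generate $\Lambda$.
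\end{Proposition}

Suppose that a member of $\LL$ has an isolated singular point $o$. The \emph{local monodromy group} at $o$ is the monodromy group of the versal deformation, acting on the Milnor fibre relative to its boundary. It is generated by the twists coming from any Morsification \cite{AGV}. Since $\Li$ is very ample, we can find a Morsification inside $\LL$. So the Milnor fibre embeds in $X$, and the local monodromy group is generated by twists along vanishing spheres of $\LL$.

We say that $o$ has type $U_{12}$ if it is semi-quasi-homogeneous with principal part $x^3+y^3+z^4$. Let $O^\#(\Lambda)$ be the finite index subgroup of $O(\Lambda)$ that acts trivially on $\Lambda^*/\Lambda$ and preserves the orientation of the maximal subspaces on which the intersection form is positive. We use Ebeling's theorem on complete vanishing lattices in the form in which Beauville applies it.

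\begin{Proposition}[\cite{Eb1}, {\cite[\S5.3]{Eb2}}, \cite{Beau}]\label{prop:eb}
If a member of $\LL$ has a point of type $U_{12}$, then the classes of the vanishing spheres are exactly the roots of $\Lambda$. The image of $\im(\mu)$ in $O(\Lambda)$ is $W(\Lambda)=O^\#(\Lambda)$.
\end{Proposition}

\subsection{Stabilization and monodromy}

Let $X$ be a closed simply connected $4$-manifold. Every mapping class has a representative that fixes a given ball. This representative is unique up to isotopy and up to the twist along the boundary of the ball by the generator of $\pi_1(SO(4))$. That twist is trivial on $X\cs\cp{2}$, because it can be undone with the circle action $[z_0:z_1:tz_2]$ on $\cp{2}$. We obtain a homomorphism
\[
\MCG(X)\to\MCG(X\cs\cp{2}).
\]
We write $\bG$ for the image of a subgroup $G$, and $\bar\mu$ for the composition with $\mu$.

An isotopy of spheres generically misses a point. Hence an isotopy class of spheres in $X$ defines one in $X\cs\cp{2}$, compatibly with the action of mapping classes and with Dehn twists.

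\subsection{Main results}

From now on, $Y$ is simply connected and $\Li=A^{\otimes5}\otimes N$, with $A$ very ample and $N$ globally generated. We embed $Y$ in a projective space by $A$, and call the sections of $A$ linear forms.

\begin{Theorem}\label{thm:1}
The action on homology is an isomorphism $\im(\bar\mu)\to O^\#(\Lambda)$.
\end{Theorem}

\begin{Theorem}\label{thm:2}
Taking the homology class is a bijection from the set of vanishing spheres, up to isotopy in $X\cs\cp{2}$, to the set of roots of $\Lambda$.
\end{Theorem}

The monodromy acts trivially on the orthogonal complement of $\Lambda$, so these statements contain those of the introduction.

Let $B$ be the Milnor fibre of $x^3+y^3+z^4$ and let $\varphi$ be its monodromy, relative to $\partial B$. Taking for $x,y,z$ linear forms that are local coordinates at a point of $Y$, we find a member of $\LL$ with this singularity. Fix a resulting embedding $B\subset X$, and let $\zeta=\varphi^{12}\in\im(\mu)$.

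\begin{Theorem}\label{thm:3}
The kernel of $\im(\mu)\to O^\#(\Lambda)$ is generated by $\zeta$ and by the products $\tau_S\tau_{S'}$, where $S$ and $S'$ are homologous vanishing spheres.
\end{Theorem}

\section{Lattices and reflections}\label{sec:lat}

In this section, $\Lambda$ is any nondegenerate lattice and $M\subset\Lambda$ is a sublattice. All groups act on $V=\Lambda\otimes\Q$. Vectors $x_1,\dots,x_m\in V$ are \emph{independent} (over $M$) if $v\mapsto((x_1,v),\dots,(x_m,v))$ maps $M$ onto $\Z^m$.

\subsection{Hyperbolic planes}

A hyperbolic plane is a lattice $U=\Z e\oplus\Z f$ with $q(e)=q(f)=0$ and $(e,f)=1$. Let $i(M)$ be the largest $r$ such that $M$ contains the orthogonal sum $U^r$.

\begin{Lemma}\label{lem:room}
Let $x_1,\dots,x_m\in V$ have integral products with $U^r$, where $m\leq r$. Then $U^r$ has an orthogonal decomposition $U^m\oplus U^{r-m}$ whose second summand is orthogonal to all the $x_j$.
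\end{Lemma}

\begin{proof}
On $U^r$, the product with $x_1$ is a multiple of the product with a primitive vector. For $r\geq2$, primitive vectors of the same norm are equivalent under $O(U^r)$ \cite{Wall}, so we can move this vector into the first plane. Then use induction.
\end{proof}

We will often use this lemma as follows. Let $U\subset M$ be a hyperbolic plane orthogonal to $x_1,\dots,x_m$, and let $z\in V$ have integral products with $M$. To \emph{adjust} $z$ in $U$ is to replace its component in $U$ by $e+nf$, for some $n\in\Z$. This changes $z$ by an element of $M$ and does not change the products $(z,x_j)$. We can choose $n$ to give $q(z)$ any value in its class modulo $\Z$. If $x_1,\dots,x_m$ are independent, then so are $x_1,\dots,x_m,z$ after the adjustment, since $(z,f)=1$.

The first part of the next lemma is a version of Eichler's criterion, compare \cite{GHS}.

\begin{Lemma}\label{lem:eichler}
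\begin{enumerate}
\item Assume $i(M)\geq3$. If $x,y\in V$ satisfy $x-y\in M$, $q(x)=q(y)$ and $(x,M)=(y,M)=\Z$, then $y\in W(M)x$.
\item Assume $M=M_0+\Z\delta$, with $i(M_0)\geq3$, $q(\delta)=1$ and $(\delta,M_0)=\Z$. Then the group generated by $W(M_0)$ and $s_\delta$ is transitive on the roots of $M$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Choose a hyperbolic plane $U\subset M$ orthogonal to $x$ and $y$, such that $Q=M\cap U^\perp$ has $i(Q)\geq2$. For $v\in Q$, put
\[
T_e(v)(z)=z+(z,e)v-\big((z,v)+q(v)(z,e)\big)e ,
\]
and define $T_f(v)$ similarly. The map $T_e$ is a homomorphism from $Q$ to $O(V)$, and $T_e(a)=s_as_{a+e}$ if $a$ is a root of $Q$. Roots generate $Q$. Indeed, if $\Z e'\oplus\Z f'\subset Q$ is a hyperbolic plane and $v\in Q$ is orthogonal to it, then $v+e'+(1-q(v))f'$ is a root, and we have two orthogonal planes at our disposal. So $T_e(Q)$ and $T_f(Q)$ lie in $W(M)$.

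Choose $u,u'\in Q$ with $(x,u)=(y,u')=-1$. Then $T_f(u)x=x+f$ and $T_f(u')y=y+f$. Finally $y-x\in Q$, and $T_e(y-x)(x+f)=y+f$ because $q(x)=q(y)$.

(2) Given a root $a$ of $M$, choose $U\subset M_0$ orthogonal to $a$ and $\delta$, such that $Q_0=M_0\cap U^\perp$ has $i(Q_0)\geq 2$. Then $Q=Q_0+\Z\delta$. Our group contains $T_e(Q_0)$. For $b\in Q_0$ with $(b,\delta)=1$, it also contains $s_\delta T_e(b)s_\delta=T_e(b-\delta)$. So it contains $T_e(Q)$, and likewise $T_f(Q)$. By the proof of (1), it moves $a$ to $\delta$.
\end{proof}

\subsection{Stabilizers}

Assume $i(M)\geq5$, and fix $\psi\in V$ with $(\psi,M)=\Z$ and a number $c\in(\psi,\psi)+\Z$. Let $\Omega$ be the following $2$-dimensional simplicial complex. Its vertices are the $x\in\psi+M$ with $q(x)=q(\psi)$ and $(x,M)=\Z$. Its edges and triangles are the independent pairs and triples of vertices whose pairwise products all equal $c$. Similar complexes are used to prove homological stability for orthogonal groups \cite{Ch}. What we need has a direct proof.

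\begin{Proposition}\label{prop:sc}
The complex $\Omega$ is connected and simply connected.
\end{Proposition}

\begin{proof}
Let $x_1,\dots,x_m$ be independent vertices, not necessarily adjacent, with $m\leq4$. There is $z\in\psi+M$ with $(z,x_j)=c$ for all $j$. After adjusting it in a plane orthogonal to the $x_j$, it is a vertex adjacent to every $x_j$, and $x_1,\dots,x_m,z$ are independent. We call such a vertex a \emph{cone point} of the family.

Let $x,y$ be independent vertices. We claim that the homotopy class $[x,y]$ of the path $x,z,y$ does not depend on the cone point $z$. Let $z'$ be another one. Take a plane $U$ orthogonal to $x,y,z,z'$ and put $z''=z+e$. This is again a cone point of $x,y$, and both families $x,y,z,z''$ and $x,y,z',z''$ are independent. If $u$ is a cone point of the first family, then the four triangles $xzu$, $yzu$, $xz''u$, $yz''u$ give a homotopy between the paths through $z$ and through $z''$. The same holds for $z'$ and $z''$, which proves the claim.

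Clearly $[y,x]=[x,y]^{-1}$. If $x$ and $y$ are adjacent, then $[x,y]$ is the class of the edge. If $x,y,w$ are independent, a cone point of this triple shows that $[x,y][y,w]=[x,w]$.

Every edge loop is thus a product of classes $[x_j,x_{j+1}]$. Given four consecutive vertices $x_0,\dots,x_3$, take a plane $U$ orthogonal to them and put $y=x_0+e$. The triples $x_j,x_{j+1},y$ are independent, so
\[
[x_0,x_1][x_1,x_2][x_2,x_3]=[x_0,y][y,x_3].
\]
We can therefore shorten the loop until it has the form $[x,y][y,x]$, which is trivial. The same choice of $y$ joins any two vertices $x,x'$ by the path $[x,y][y,x']$.
\end{proof}

We combine this with the usual covering argument for groups acting on simply connected complexes, compare \cite{Br}.

\begin{Proposition}\label{prop:crit}
Assume $i(M)\geq5$ and $(\psi,M)=\Z$. Let $G$ be a group acting on $V$ by isometries that preserve $M$ and $\psi+M$. Let $H\subset G$ be a subgroup that fixes $\psi$ and whose image contains $W(M\cap\psi^\perp)$. Suppose that $g\in G$ and $h\in H$ satisfy the following conditions.
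\begin{enumerate}
\item $G$ is generated by $H$ and $g$.
\item The vectors $\psi$, $\psi'=g\psi$ and $\psi''=hg\psi$ are independent.
\item $g^2\in H$, and $g$ normalizes the stabilizer $H'$ of $\psi'$ in $H$.
\item $g^{-1}hg\in HgH$.
\end{enumerate}
Then the stabilizer of $\psi$ in $G$ is $H$.
\end{Proposition}

\begin{proof}
Take $c=(\psi,\psi')$. Consider the graph with vertex set $G/H$ in which $aH$ and $bH$ are adjacent when $a^{-1}b\in HgH$. This relation is symmetric by (3), and the graph is connected by (1). The map $aH\mapsto a\psi$ sends it $G$-equivariantly to the $1$-skeleton of $\Omega$.

The neighbours of $H$ are the cosets $kgH$ with $k\in H$. They map onto the neighbours of $\psi$, by Lemma \ref{lem:eichler}(1) applied to $M\cap\psi^\perp$. They map injectively, because $kgH=gH$ for $k\in H'$ by (3). So our map is a covering of graphs.

By (2) and (4), the vectors $\psi,\psi',\psi''$ span a triangle, and its boundary lifts to the closed path $H,gH,hgH$. The image of $H'$ contains $W(M\cap\psi^\perp\cap\psi'^\perp)$. So by Lemmas \ref{lem:room} and \ref{lem:eichler}(1), $H'$ is transitive on the triangles containing the edge $\psi\psi'$. It fixes $H$ and $gH$, and $G$ is transitive on the oriented edges of our graph. Hence every lift of the boundary of every triangle is closed. By Proposition \ref{prop:sc}, the covering is an isomorphism.
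\end{proof}

\subsection{Relations between reflections}

\begin{Definition}
Let $\hW(\Lambda)$ be the group with one generator $t_a$ for each root $a$ of $\Lambda$, and relations
\[
t_a^2=1,\qquad t_at_bt_a=t_{s_a(b)} .
\]
It acts on $V$ by $t_a\mapsto s_a$, and we denote the kernel of this action by $K$. For $M\subset\Lambda$, let $\hW_M$ be the subgroup generated by the $t_a$ with $a$ a root of $M$.
\end{Definition}

We have $t_{-a}=t_a$ and $kt_ak^{-1}=t_{k(a)}$ for all $k\in\hW(\Lambda)$. In particular, $K$ is central.

\begin{Corollary}\label{cor:stab}
If $i(M)\geq5$ and $(\psi,M)=\Z$, then the stabilizer of $\psi$ in $\hW_M$ is $\hW_{M\cap\psi^\perp}$.
\end{Corollary}

\begin{proof}
Take a vector of $M$ whose product with $\psi$ is $1$, and adjust it in a plane $\Z e\oplus\Z f$ orthogonal to $\psi$ so as to get a root $\delta$. Then adjust $f$ in a plane orthogonal to $\psi$ and $\delta$ so as to get a root $b$. We have $(b,\psi)=0$ and $(b,\delta)=1$, and $\psi,\delta,b$ are independent.

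Apply Proposition \ref{prop:crit} to $G=\hW_M$, $H=\hW_{M\cap\psi^\perp}$, $g=t_\delta$ and $h=t_b$. Condition (1) follows from Lemma \ref{lem:eichler}(2). Condition (2) holds since $\psi'=\psi-\delta$ and $\psi''=\psi-\delta+b$. The group $H'$ fixes $\delta$ and so commutes with $t_\delta$, which gives (3). Finally $t_\delta t_bt_\delta=t_{b-\delta}=t_bt_\delta t_b$, which gives (4).
\end{proof}

\begin{Proposition}\label{prop:K}
If $i(\Lambda)\geq5$, then $K$ has order at most two.
\end{Proposition}

\begin{proof}
Write $\Lambda=U^5\oplus\Lambda'$, and let $b_1,\dots,b_n$ be a basis of $\Lambda'$, with dual basis $\psi_1,\dots,\psi_n$ of $\Lambda'\otimes\Q$. Put $M_k=U^5\oplus\langle b_1,\dots,b_k\rangle$, so that $M_{k-1}=M_k\cap\psi_k^\perp$. The group $K$ fixes every $\psi_k$. Applying Corollary \ref{cor:stab} $n$ times gives $K\subset\hW_{U^5}$. More precisely, $K$ lies in the subgroup $\hW^+\subset\hW_{U^5}$ of elements of determinant one.

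The group $\hW^+$ is perfect. It is generated by the products $t_at_b$. Taking $d=e+f$ in a plane orthogonal to $a$ and $b$, we see that it is generated by the products $t_at_d$ with $a,d$ orthogonal and independent. By adjusting, we find a root $d'$ with $(d',a)=(d',d)=1$. Then $t_a,t_{d'},t_d$ satisfy the Coxeter relations of the symmetric group on four letters. The product $t_at_d$ corresponds to a double transposition, which is a commutator of even permutations.

The image $W^+$ of $\hW^+$ in $O(U^5)$ is $\Spin_{5,5}(\Z)/\pm1$. Indeed, the product of two roots in the Clifford algebra lies in $\Spin_{5,5}(\Z)$. Conversely, this Chevalley group is generated by its root elements, which act as transformations $T_e(v)$. Its universal central extension is the Steinberg group of type $D_5$ over $\Z$ \cite{St}, and the kernel of that extension has order two \cite{Behr}. So the universal central extension $\widetilde W\to W^+$ has a kernel of order four. As $\hW^+$ is perfect, this kernel maps onto $K$.

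Take three pairwise orthogonal roots $a,b,d$ of $U^5$. The elements $ab$ and $bd$ anticommute in the Clifford algebra. So the commutator of lifts of $s_as_b$ and $s_bs_d$ to $\widetilde W$ is a nontrivial element of the kernel. Its image in $K$ is $[t_at_b,t_bt_d]=1$.
\end{proof}

To recognize the nontrivial element of $K$, we use the spin number of \cite{KLMM2}, in the following form. In the next lemma, positive refers to the intersection form, for which roots have square $-2$.

\begin{Lemma}\label{lem:spin}
Suppose that $w\in\hW(\Lambda)$ preserves a maximal positive subspace $P\subset\Lambda\otimes\R$, and acts on $P$ as $-1$ on a plane and as $+1$ on its orthogonal complement. Then $w^2\neq1$.
\end{Lemma}

\begin{proof}
The space of maximal positive subspaces is contractible. Fix an orientation and a spin structure on its tautological bundle. Each element of $W(\Lambda)$ preserves the orientation and has two lifts to the spin structure. The subspaces orthogonal to a root $a$ form a nonempty connected set, over which $s_a$ acts trivially on the bundle. Let $\tilde s_a$ be the lift that acts trivially on the spin structure over this set. These lifts satisfy the relations of $\hW(\Lambda)$, so this group acts on the spin structure. Over $P$, the element $w$ lifts a rotation by $\pi$, and so its square is $-1\in\Spin(P)$.
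\end{proof}

\section{Connected sum with the projective plane}\label{sec:top}

\subsection{Isotopies of spheres}

A class $\alpha\in H_2(Z)$ is \emph{ordinary} if $\alpha\cdot y\not\equiv y\cdot y \pmod 2$ for some $y\in H_2(Z)$.

\begin{Proposition}[\cite{AKMRS}]\label{prop:akmrs}
Let $S$ and $S'$ be oriented spheres embedded in a smooth simply connected $4$-manifold $Z$. Assume that they represent the same ordinary class and that each has simply connected complement. Then they are isotopic in $Z\cs(S^2\times S^2)$, the sum being taken away from $S\cup S'$.
\end{Proposition}

\begin{Proposition}\label{prop:two}
Let $X$ be a closed simply connected $4$-manifold and let $C_1,C_2\subset X$ be disjoint spheres of square $-2$. Let $S,S'\subset X\setminus(C_1\cup C_2)$ be oriented embedded spheres that are homologous in $X$. Assume that
\begin{enumerate}
\item the complements of $C_1\cup C_2\cup S$ and of $C_1\cup C_2\cup S'$ are simply connected;
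\item there are classes $x,y\in H_2(X)$ of even square whose products with $(C_1,C_2,S)$ are $(1,0,0)$ and $(0,0,1)$ respectively.
\end{enumerate}
Then $S$ and $S'$ are isotopic in $X\cs\cp{2}$.
\end{Proposition}

\begin{proof}
Tube a smooth conic of $\cp{2}$ to $C_1$ and $C_2$, along arcs that miss $S\cup S'$. We get a sphere $F\subset X\cs\cp{2}$ of square zero, with $x\cdot F=1$ and $y\cdot F=0$. Let $Z$ be its complement.

The group $\pi_1(Z\setminus S)$ is normally generated by meridians of $F$ and $S$. These meridians can be taken in $X\setminus(C_1\cup C_2\cup S)$, away from the ball and the two arcs used in the construction. By (1), they are trivial. So $Z\setminus S$ is simply connected, and so is $Z\setminus S'$.

Make $S$ and $S'$ transverse, and let $\Pi=\pi_1(Z\setminus(S\cup S'))$. By the above, $\Pi$ is generated by finitely many conjugates of a meridian of $S$, and also by finitely many conjugates of a meridian of $S'$. A finger move of $S$ through $S'$ is an isotopy of $S$ in $Z$. For a suitable guiding arc, it divides $\Pi$ by the commutator of any given conjugates of the two meridians \cite{Cas}. After finitely many finger moves, $\Pi$ is therefore abelian, and hence cyclic.

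Represent $x$ by a surface. By tubing along $F$, $S$ and $S'$, we can assume that it meets $F$ once and misses $S\cup S'$. So the meridian of $F$ is null-homologous in $Z\setminus(S\cup S')$, hence trivial in $\Pi$. Moreover $H_2(\Pi)=0$, so by Hopf's theorem every class in $H_2(Z\setminus(S\cup S'))$ is spherical. It follows that $x$ is represented by an immersed sphere that meets $F$ once and misses $S\cup S'$. Remove its double points by tubing into parallel copies of $F$. The result is an embedded sphere $F'$ of even square, which meets $F$ once and misses $S\cup S'$.

A neighbourhood of $F\cup F'$ is a punctured $S^2\times S^2$. Thus
\[
X\cs\cp{2}=X'\cs(S^2\times S^2),\qquad S,S'\subset X'.
\]
The manifolds $X'$, $X'\setminus S$ and $X'\setminus S'$ are simply connected. The class $y-(y\cdot F')F$ lies in $H_2(X')$, has even square, and has product $1$ with $S$. So the class of $S$ is ordinary in $X'$, and Proposition \ref{prop:akmrs} applies.
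\end{proof}

\subsection{The singularity $U_{12}$}

Recall that $B$ is the Milnor fibre of $x^3+y^3+z^4$ and that $\varphi$ is its monodromy. The intersection form of $B$ is nondegenerate, with $b^+=2$ and $b^-=10$, and $\varphi$ is the product of the twists along twelve vanishing spheres \cite{AGV}.

On homology, $\varphi^6$ acts as the involution $z\mapsto-z$. The quotient of $B$ by this involution is the Milnor fibre of the singularity $D_4$, which is negative definite. We conclude that
\begin{equation}\label{eq:six}
\varphi^6\text{ acts as }-1\text{ on a maximal positive subspace of }H_2(B,\R).
\end{equation}
The mapping class $\varphi^{12}$ is the twist of a collar of $\partial B$ along the circle action with weights $(4,4,3)$, see \cite[Proposition 2.14]{KLMM1}.

\begin{Proposition}\label{prop:zeta}
On $B\cs\cp{2}$, the mapping class $\varphi^{12}$ is trivial relative to the boundary.
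\end{Proposition}

\begin{proof}
It suffices to extend the circle action from $\partial B$ to $B\cs\cp{2}$, since the extension untwists the collar. We follow the method of \cite{MM} and \cite{Man}. All the surfaces below are small deformations of the singularity in a fixed Milnor ball. This identifies their boundaries with the link, and all diffeomorphisms are relative to the boundary.

Let $R_\eta$ be the blow-up at the origin of the surface $x^3+y^3+z^4-\eta z^3=0$. In the chart $x=zx'$, $y=zy'$, its equation is $x'^3+y'^3+z-\eta=0$. It is also smooth in the other two charts. So for small $\eta$, the surface $R_\eta$ is diffeomorphic to $R=R_0$. The latter retracts onto three concurrent lines. It is simply connected and negative definite with $b_2=3$, and it carries the circle action, with a fixed point.

For $\eta\neq0$, the exceptional curve of $R_\eta$ is a smooth plane cubic $D_1$. We obtain $B$ by smoothing the singular point. That is, we replace a tubular neighbourhood $\nu D_1$ by the complement of a tubular neighbourhood of a plane section in a smooth cubic surface. Blow down a line of this cubic surface. We get $Z=\cp{2}\cs5\cpb$, with a torus $D_2\simeq D_1$ passing through the image of the line. Let $D^\circ$ be the complement in $D_2$ of a small disc around that point.

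Let $B^\circ$ be obtained by gluing $R\setminus\nu D_1$ to $Z\setminus\nu D_2$ along the circle bundles over $D^\circ$ only. Then $B$ is the union of $B^\circ$ and a $4$-ball. The ball is the part of a neighbourhood of the line that lies outside the neighbourhood of the plane section.

Now remove from $R$ and from $Z$ only the disc bundles over $D^\circ$, and glue the complements along the whole boundary of these disc bundles. The result $B'$ is the union of $B^\circ$ and a disc bundle over $S^2$ with boundary $S^3$. So $B'$ is $B\cs\cp{2}$ or $B\cs\cpb$.

On the other hand, the disc bundle over $D^\circ$ is a neighbourhood of a wedge of two circles, and the gluing map extends over it. So $B'$ is obtained from $R\cs Z$ by surgery on two circles. As $R\cs Z$ is simply connected and $Z$ is not spin,
\[
B'\simeq R\cs Z\cs2(\cp{2}\cs\cpb)=R\cs3\cp{2}\cs7\cpb .
\]
This has signature $-7$, while $B$ has signature $-8$. Hence $B'=B\cs\cp{2}$.

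Finally, at a fixed point of a circle action with weights $(a,b)$, we can form an equivariant connected sum with either $\cp{2}$ or $\cpb$, using one of the actions $[z_0:t^az_1:t^{\pm b}z_2]$. The result again has a fixed point. So the action on $R$ gives the required action on $B'$.
\end{proof}

\section{Nodal surfaces}\label{sec:nod}

\subsection{Marked nodes}

For $0\leq j\leq4$, consider the ordered configurations $P=(p_1,\dots,p_j)$ of distinct points of $Y$, no three of which are collinear. They form the complement in $Y^j$ of a subset of complex codimension at least two, so their space is simply connected. Let $Y_P$ be the blow-up of $Y$ at $P$, with exceptional divisor $E=E_1+\dots+E_j$, and let $\Li_P=\Li(-2E)$. The members of $|\Li_P|$ correspond to the members of $\LL$ that are singular along $P$.

\begin{Lemma}\label{lem:ample}
The bundle $\Li_P$ is very ample, and $\dim|\Li_P|$ depends only on $j$. If $j\leq3$, then $|\Li_P|$ has a member with a point of type $U_{12}$, and its sections restrict to arbitrary quadratic forms on $E_1,\dots,E_j$, independently.
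\end{Lemma}

\begin{proof}
The ideal of $P$ in the projective space is generated by quadrics. So $A^{\otimes2}(-E)$ is globally generated and $A^{\otimes3}(-E)$ is very ample. The bundle $\Li_P$ is the product of these two bundles and $N$.

In what follows, we multiply forms of degree five by a section of $N$ that does not vanish at the point under consideration. Take a quadric that vanishes at all the points of $P$ except $p_i$. Its square, multiplied by linear forms, realizes any $1$-jet at $p_i$ and is singular at the other points. So the conditions defining $|\Li_P|$ are independent. If $j\leq3$, there is a linear form vanishing at all the points of $P$ except $p_i$. Its cube, multiplied by quadrics, gives the statement on quadratic forms.

For the remaining statement we can assume $j=3$. Let $w$ be a linear form vanishing on $P$ but not at some point $o\in Y$. Let $x,y,z$ be linear forms that are local coordinates at $o$, such that the tangent line to the curve $x=y=0$ at $o$ misses $P$. Let $z_i$ be a linear form that vanishes at $o$ and $p_i$, but not on that line. Then
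\[
w^2(x^3+y^3)+wzz_1z_2z_3
\]
is singular along $P$ and has type $U_{12}$ at $o$.
\end{proof}

The pairs formed by a configuration $P$ and a member of $|\Li_P|$ make up a projective bundle over the configuration space. Let $\SSS_j$ be the connected open subset where the member is smooth and meets each $E_i$ in a smooth conic. It parametrizes the minimal resolutions of the surfaces in $\LL$ with exactly $j$ ordered nodes, no three of which are collinear. The conics are the exceptional $(-2)$-curves.

\begin{Definition}
Let $G_j$ be the monodromy group of the family of smooth surfaces over $\SSS_j$. Let $\VV_j$ be the set of vanishing spheres of the paths in $\SSS_j$ that end at a surface with one further node.
\end{Definition}

By \cite[Lemma 1.5]{Nori}, the fundamental group of a general fibre of $\SSS_j$ over the simply connected configuration space surjects onto $\pi_1(\SSS_j)$. So $G_j$ is the monodromy group of $|\Li_P|$ for general $P$. The surfaces with a further node form an irreducible family, so $\VV_j$ is a single $G_j$-orbit. Thus the results of \S\ref{sec:setting}, applied to $(Y_P,\Li_P)$, describe $G_j$ and $\VV_j$.

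We now place all these objects on one manifold. Fix a general point of $\SSS_4$, with nodes $p_1,\dots,p_4$. Let $X$ be the resolved surface and $C_1,\dots,C_4$ its exceptional curves, with their complex orientations. Among the nearby surfaces that keep the first $j$ nodes, the other nodes are smoothed by independent parameters $t_i$, $i>j$. After the base change $t_i=u_i^2$, this family has a simultaneous resolution \cite{At}. This identifies $X$ with the surface over a nearby point of $\SSS_j$, in such a way that $C_i$ is the vanishing sphere of $p_i$ for $i>j$. Changing the sign of $u_i$ changes the identification by $\tau_{C_i}$.

We fix these identifications, compatibly for all $j$. Then $G_j\subset\MCG(X)$, the group $G_0$ is $\im(\mu)$, and $\VV_0$ is the set of all vanishing spheres. The same construction works along a path and gives the following principle.
\begin{quote}
For $k>j$, a path in $\SSS_k$ can be pushed to a path in $\SSS_j$ by smoothing the last $k-j$ nodes. The two parallel transports agree up to twists along the exceptional curves of those nodes.
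\end{quote}
In particular, $C_i\in\VV_j$ for $i>j$, and we have $\VV_{j+1}\subset\VV_j$ and $G_{j+1}\subset G_j$. The elements of $G_j$ are represented by diffeomorphisms that preserve each of the oriented spheres $C_1,\dots,C_j$.

Let $\Lambda_j\subset\Lambda$ be the orthogonal complement of $C_1,\dots,C_j$. It is nondegenerate.

\begin{Lemma}\label{lem:levels}
Let $0\leq j\leq3$.
\begin{enumerate}
\item The classes of the spheres in $\VV_j$ are exactly the roots of $\Lambda_j$, and $G_j$ acts on $\Lambda$ through $W(\Lambda_j)$.
\item The classes of $C_{j+1},\dots,C_4$ are independent over $\Lambda_j$.
\item $i(\Lambda_j)\geq5$.
\item The complement of $C_1\cup C_2\cup C_3$ in $X$ is simply connected.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The image in $H_2(Y_P)$ of a class of $X$ is determined by its image in $H_2(Y)$ and its products with the $E_i$, which are its products with the $C_i$. So $\Lambda_j$ is the vanishing lattice of $|\Li_P|$. Now apply Lemma \ref{lem:ample} and Proposition \ref{prop:eb}.

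(2) By (1), $C_{k+1}$ is a root of $\Lambda_k$ for each $k\leq 3$. So some class of $\Lambda$ is orthogonal to $C_1,\dots,C_k$ and has product $1$ with $C_{k+1}$.

(3) A member of $\LL$ has the singularity $x^5+y^5+z^5$. Its Milnor lattice maps to $\Lambda$, preserving the form. Modulo its radical, this Milnor lattice is the primitive lattice of a quintic surface in $\cp{3}$, which is even, with $b^+=8$, $b^-=44$ and discriminant group $\Z/5$. By \cite[Corollary 1.13.5]{Nik}, it contains $U^8$. So $i(\Lambda)\geq8$, and we conclude with Lemma \ref{lem:room}.

(4) This complement is diffeomorphic to a general hyperplane section of $Y\setminus\{p_1,p_2,p_3\}$, embedded by $\Li_P$. It is simply connected by the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S5.1]{GM}.
\end{proof}

\subsection{Permuting the nodes}

For a permutation $\pi$ of $\{1,2,3,4\}$, choose a path in $\SSS_4$ from the base point to the same surface with its nodes in the order $p_{\pi(1)},\dots,p_{\pi(4)}$. Parallel transport gives $g_\pi\in\MCG(X)$, with $g_\pi(C_i)=C_{\pi(i)}$. It is well defined modulo $G_4$, and $g_\pi g_\rho\in g_{\pi\rho}G_4$.

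Smoothing the last $4-j$ nodes along the path, we see that $g_\pi G_jg_\pi^{-1}$ is the group defined like $G_j$ from the nodes $p_{\pi(1)},\dots,p_{\pi(j)}$. This group does not depend on the order of these nodes. If $\pi$ fixes $1,\dots,j$, the smoothed path is a loop in $\SSS_j$. We have proved the following.

\begin{Lemma}\label{lem:perm}
If $\pi$ preserves the set $\{1,\dots,j\}$, then $g_\pi$ normalizes $G_j$. If $\pi$ fixes each of $1,\dots,j$, then $g_\pi\in G_j$.\qed
\end{Lemma}

\begin{Proposition}\label{prop:gen}
Let $j\in\{0,1\}$ and let $g=g_\pi$, where $\pi$ is the transposition of $j+1$ and $j+2$. Then $G_j$ is generated by $G_{j+1}$ and $g$.
\end{Proposition}

\begin{proof}
Write $P=(p_1,\dots,p_j)$, $p=p_{j+1}$ and $p'=p_{j+2}$, and let $C,C'$ be the exceptional curves of $p,p'$. The groups $G_{j+1}$ and $gG_{j+1}g^{-1}$ are the monodromy groups of the members of $|\Li_P|$ that are singular at $p$ and at $p'$ respectively. Let $G^*$ be the group they generate. It contains $G_{j+2}$, $\tau_C$ and $\tau_{C'}$. Since $g\in G_j$, it is enough to show that $G_j\subset G^*$.

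Take a general pencil $\ell$ of members of $|\Li_P|$ that are singular at both $p$ and $p'$, through the base point. All but finitely many of its members lie in $\SSS_{j+2}$. Call the others special. A special member has isolated singularities in $Y_P$. By the last statement of Lemma \ref{lem:ample}, at least one of $p,p'$ is an ordinary node of it. Choose small disjoint discs in $\ell$ around the special members.

Perturb $\ell$ to a general pencil $\ell'$ in $|\Li_P|$, and identify it with $\ell$. By Proposition \ref{prop:lef}, the monodromy group of $\ell'$ is $G_j$. Outside the discs, the members of $\ell'$ are obtained from those of $\ell$ by smoothing $p$ and $p'$, except at finitely many parameters where one of these nodes persists. So along paths that avoid the discs, the parallel transports of $\ell'$ and $\ell$ agree up to $\tau_C$ and $\tau_{C'}$. In particular, loops that avoid the discs have monodromy in $G^*$. Moreover, $G^*$ can be defined at any point of $\SSS_{j+2}$, and these transports preserve it.

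It remains to consider the loops inside one disc. Their monodromy lies in the product of the local monodromy groups at the singular points $o\in Y_P$ of the special member. If $o$ is $p$ or $p'$ and is an ordinary node, its local group is generated by $\tau_C$ or $\tau_{C'}$. Otherwise, the special member has an ordinary node $p^*\in\{p,p'\}$ distinct from $o$. The members singular at $p^*$ form a very ample system on the blow-up of $Y_P$ at $p^*$. As explained in \S\ref{sec:setting}, the local group at $o$ is then contained in the monodromy group of that system. In both cases it lies in $G^*$.
\end{proof}

\section{Proof of Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3}}\label{sec:proof}

\subsection{Smoothing the nodes one at a time}

The groups $\bG_j\subset\MCG(X\cs\cp{2})$ act on $\Lambda$.

\begin{Proposition}\label{prop:main}
For $j=2,1,0$, the stabilizer in $\bG_j$ of the homology class of $C_{j+1}$ is $\bG_{j+1}$.
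\end{Proposition}

\begin{proof}
We start with $j=2$. Every sphere of $\VV_2$ is the image of $C_3$ under a diffeomorphism that preserves $C_1$, $C_2$ and $\Lambda$. The lattice $\Lambda$ is even. So by Lemma \ref{lem:levels}(2) and (4), two homologous spheres of $\VV_2$ satisfy the assumptions of Proposition \ref{prop:two}. They are therefore isotopic in $X\cs\cp{2}$.

Each root $a$ of $\Lambda_2$ is thus represented by a unique sphere $S_a$ of $\VV_2$, up to isotopy in $X\cs\cp{2}$. By uniqueness, $\tau_{S_a}(S_b)=S_{s_a(b)}$. So $t_a\mapsto\tau_{S_a}$ defines a surjective homomorphism $\hW(\Lambda_2)\to\bG_2$, compatible with the actions on $\Lambda_2$. By Corollary \ref{cor:stab}, the stabilizer of $[C_3]$ in $\bG_2$ is generated by the twists $\tau_{S_a}$ with $a$ a root of $\Lambda_3$. By Lemma \ref{lem:levels}(1), these $S_a$ belong to $\VV_3$. So the stabilizer is $\bG_3$.

Now let $j\in\{0,1\}$ and assume the statement for $j+1$. We apply Proposition \ref{prop:crit} with
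\[
M=\Lambda_j,\qquad \psi=[C_{j+1}],\qquad G=\bG_j,\qquad H=\bG_{j+1}.
\]
For $g$ and $h$, we take the images of the elements $g_\pi$ given by the transpositions $(j+1,j+2)$ and $(j+2,j+3)$. By Lemma \ref{lem:perm}, $g\in G$ and $h\in H$. By Lemma \ref{lem:levels}, $i(M)\geq5$, and the image of $H$ is $W(M\cap\psi^\perp)$. We check the four conditions.

Condition (1) is Proposition \ref{prop:gen}. We have $\psi'=[C_{j+2}]$ and $\psi''=[C_{j+3}]$, so condition (2) follows from Lemma \ref{lem:levels}(2). By the induction hypothesis, $H'=\bG_{j+2}$. This group is normalized by $g$, by Lemma \ref{lem:perm}, and $g^2\in\bG_4\subset H$. This is condition (3). Finally, $g^{-1}hg$ and $hgh^{-1}$ induce the same permutation of the nodes. They differ by an element of $\bG_4$, which gives condition (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The classes of the vanishing spheres are the roots of $\Lambda$, by Lemma \ref{lem:levels}(1). Write two homologous vanishing spheres as $k(C_1)$ and $k'(C_1)$, with $k,k'\in G_0$. Then $k^{-1}k'$ fixes the class of $C_1$. By Proposition \ref{prop:main}, its image in $\bG_0$ lies in $\bG_1$. So it fixes the isotopy class of $C_1$ in $X\cs\cp{2}$.
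\end{proof}

\subsection{The last relation}

Write $\varphi=\tau_{S_1}\cdots\tau_{S_{12}}$, where the $S_i\subset B\subset X$ are vanishing spheres with classes $a_i$. Put $\hat\varphi=t_{a_1}\cdots t_{a_{12}}\in\hW(\Lambda)$.

\begin{Lemma}\label{lem:last}
The kernel $K$ of $\hW(\Lambda)\to W(\Lambda)$ is generated by $\hat\varphi^{12}$.
\end{Lemma}

\begin{proof}
The space $\Lambda\otimes\R$ is the orthogonal sum of $H_2(B,\R)$ and a subspace on which $\hat\varphi$ acts trivially. The element $\hat\varphi^6$ acts as an involution, so $\hat\varphi^{12}\in K$. By \eqref{eq:six} and $b^+(B)=2$, Lemma \ref{lem:spin} applies to $\hat\varphi^6$. So $\hat\varphi^{12}\neq1$, and we conclude with Proposition \ref{prop:K}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Theorem \ref{thm:2}, sending $t_a$ to the twist along the vanishing sphere of class $a$ defines a surjective homomorphism $\hW(\Lambda)\to\im(\bar\mu)$, compatible with the actions on $\Lambda$. So the kernel of $\im(\bar\mu)\to W(\Lambda)=O^\#(\Lambda)$ is the image of $K$. By Lemma \ref{lem:last}, it is generated by the image of $\zeta=\varphi^{12}$. Taking the connected sum inside $B$, we see from Proposition \ref{prop:zeta} that this image is trivial.
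\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
The products $\tau_S\tau_{S'}$, for $S$ and $S'$ homologous, generate a normal subgroup of $\im(\mu)$ that acts trivially on $\Lambda$. In the quotient by this subgroup, $\tau_S$ depends only on the class of $S$. So this quotient is a quotient of $\hW(\Lambda)$, and Lemma \ref{lem:last} applies.
\end{proof}

\subsection{About the monodromy on $X$}\label{sec:sharp}

The summand $\cp{2}$ cannot be removed from Theorem \ref{thm:1}. Let $Y$ be a quintic threefold and $\Li=\OO(32)$. The canonical class $K_X$ and the signature $\sigma(X)=-55680$ are both divisible by $32$. The canonical spin$^c$ structure has Seiberg--Witten invariant $\pm1$ and a moduli space of dimension zero, and the vanishing spheres are orthogonal to $K_X$. Under these conditions, \cite[Theorem B]{KLMM2} states that a product of twists along such spheres can be smoothly isotopic to the identity only if its spin number vanishes. The spin number records the action of the corresponding element of $K$ on the spin structure in the proof of Lemma \ref{lem:spin}. It is nonzero for $\hat\varphi^{12}$. So $\zeta\neq1$ in $\MCG(X)$, although $\zeta$ acts trivially on homology. Further examples of this kind are constructed in \cite{YZ}.

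We do not know whether the summand can be removed from Theorem \ref{thm:2}.

\begin{Question}
Are two homologous vanishing spheres always smoothly isotopic in $X$?
\end{Question}

By Theorem \ref{thm:3} and Proposition \ref{prop:K}, a positive answer would show that $\im(\mu)$ is a central extension of $O^\#(\Lambda)$ by a group of order at most two, generated by $\zeta$. A negative answer would give exotic pairs of spheres arising from algebraic degenerations, which become isotopic after one sum with $\cp{2}$.

\end{document}
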